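\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Perturbations of affine $K$-systems]{Ergodicity and centralizers of perturbed affine $K$-systems}
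\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an affine $K$-system on a compact homogeneous space need not be stably ergodic, and that its perturbations need not have Lie centralizer. This answers a question of Pugh and Shub and disproves a conjecture of Damjanovi\'c, Wilkinson, Wu and Xu. The example is a translation in dimension four. Each of its $C^\infty$-neighborhoods contains $K$-systems with non-Lie centralizer, and maps with Lie centralizer of every dimension at least two. We also prove a general obstruction: an affine diffeomorphism with eigenvalue $1$ or $-1$ on the abelianization is never stably ergodic.
\end{abstract}

\subjclass[2020]{37D30, 37A25, 37C79, 37C85}
\maketitle
\tableofcontents

\section{Introduction}

A dynamical property that survives all algebraic perturbations of an algebraic system might be expected to survive all smooth ones. For affine maps of compact homogeneous spaces, the systems that stay ergodic under affine perturbations are exactly the $K$-systems. These are also exactly the systems whose affine perturbations all have a Lie group of symmetries. Both properties have been expected to persist when the perturbation is only required to be smooth. Our main results say that neither does.

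The reason is that an affine perturbation keeps the homogeneous space fixed, whereas a smooth perturbation can imitate a deformation of the lattice.

\begin{definition}\label{def:affine}
Let $G$ be a connected Lie group and $B$ a closed subgroup such that $X=G/B$ is compact and has a $G$-invariant probability volume $m$. A diffeomorphism of $X$ is \emph{affine} if it has the form $gB\mapsto a\Phi(g)B$, where $a\in G$ and $\Phi$ is an automorphism of $G$ with $\Phi(B)=B$. It is a \emph{translation} if $\Phi=\id$, and an \emph{affine $K$-system} if it has the Kolmogorov property with respect to $m$.

A volume-preserving diffeomorphism is \emph{stably ergodic} if all volume-preserving $C^2$ diffeomorphisms in some $C^1$-neighborhood of it are ergodic.

The \emph{centralizer} $\cZ^\infty(f)$ is the group of $C^\infty$ diffeomorphisms that commute with $f$, with the $C^\infty$ topology. Lie groups are finite-dimensional.
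\end{definition}

\subsection{Ergodicity of perturbations}
Grayson, Pugh and Shub \cite{GPS} proved that the time-one map of the geodesic flow of a closed hyperbolic surface is stably ergodic, and Pugh and Shub \cite{PS00} extended this to accessible affine maps. By work of Dani \cite{Dani}, Brezin and Shub \cite{BS}, and Starkov \cite[Appendix]{PS04}, an affine map is stably ergodic \emph{among affine maps} if and only if it is a $K$-system. Pugh and Shub asked whether such a map is always stably ergodic (see \cite{PS04,Shub}); for tori the question goes back to \cite{HPS}.

The cases left open are essentially accessible but not accessible. Rodriguez Hertz \cite{RH} obtained a positive answer for a class of toral automorphisms with two-dimensional center; see also Avila and Viana \cite{AV}. Essential accessibility is known to be unstable among general partially hyperbolic maps. Whether it is stable at affine maps is recorded as open in \cite[after Conjecture 1]{DWWX1}.

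\begin{notation}
Let $\T=\R/\Z$, and let $a_t\in\PSL$ be the diagonal matrix with entries $e^{t/2},e^{-t/2}$. Fix a torsion-free cocompact lattice $\Gamma<\PSL$ and a surjective homomorphism $\nu\colon\Gamma\to\Z$. For $\alpha\in\R$ put
\[
B_\alpha=\{(\gamma,\alpha\nu(\gamma))\mid\gamma\in\Gamma\},\qquad X_\alpha=(\PSL\times\T)/B_\alpha,
\]
and let $f_\alpha$ be the translation of $X_\alpha$ by $(a_1,0)$.
\end{notation}

\begin{theorem}\label{thm:example}
If $\alpha$ is irrational, then $f_\alpha$ is an affine $K$-system. It is a $C^\infty$-limit of volume-preserving diffeomorphisms that are neither ergodic nor essentially accessible.
\end{theorem}

The proof takes a few lines. In suitable coordinates $f_\alpha$ is a circle extension of the geodesic flow whose cocycle is the integral of a closed $1$-form. Such extensions are familiar from the theory of compact group extensions \cite{Brin,Dolgopyat}, and we claim no novelty for the fact that their ergodicity depends on the periods of the form. The point is that they are affine.

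The instability does not depend on this skew-product structure. Write $\fg$ and $\fb$ for the Lie algebras of $G$ and $B$. We call $\fg/([\fg,\fg]+\fb)$ the \emph{abelianization} of $G/B$.

\begin{theorem}\label{thm:affine}
Let $f(gB)=a\Phi(g)B$ be affine. If $D\Phi$ has the eigenvalue $1$ or $-1$ on the abelianization, then $f$ is a $C^\infty$-limit of volume-preserving diffeomorphisms with nonconstant smooth invariant functions. In particular, $f$ is not stably ergodic.
\end{theorem}

\begin{corollary}\label{cor:affine}
If the abelianization is nonzero, then no translation of $G/B$ is stably ergodic. An affine $K$-system whose accessibility classes have codimension one is never stably ergodic.
\end{corollary}

We do not prove a converse. In particular, we do not decide whether an affine $K$-system is stably ergodic when no eigenvalue on the abelianization is a root of unity.

\subsection{Centralizers of perturbations}
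Centralizers are generically trivial among $C^1$ diffeomorphisms \cite{BCW} and in many hyperbolic settings \cite{PY}. Near an affine map one hopes instead to list all the centralizers that occur. This has been done in a number of cases, starting with \cite{DWX}; see \cite{Wang,WW} for recent ones.

Damjanovi\'c, Wilkinson, Wu and Xu proved that an affine map has Lie centralizer if and only if it is ergodic \cite{DWWX1,DWWX2}, and they proposed a general program for perturbations of affine $K$-systems. Its first step is \cite[Conjecture 1]{DWWX1}: if $f$ is a $C^\infty$ diffeomorphism sufficiently $C^1$-close to an affine $K$-system, then $\cZ^\infty(f)$ is a $C^0$-closed Lie subgroup of $\Diff^\infty(X)$. They point out that this holds in the accessible case. They also ask whether the dimension of the centralizer is uniformly bounded near a given affine $K$-system. The conjecture fails, and there is no such bound.

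\begin{theorem}\label{thm:centralizers}
Let $\alpha$ be irrational. Every $C^\infty$-neighborhood of $f_\alpha$ contains the following.
\begin{enumerate}
\item A volume-preserving diffeomorphism whose centralizer has an infinite-dimensional Fr\'echet space as a closed subgroup.
\item For each $r\ge1$, a volume-preserving diffeomorphism that is conjugate to an affine $K$-system by a volume-preserving $C^r$ diffeomorphism, and whose centralizer is neither a Lie group nor closed in the group of homeomorphisms.
\item For each $d\ge2$, a diffeomorphism whose centralizer is a Lie group of dimension $d$.
\end{enumerate}
\end{theorem}

By (2), the conjecture cannot be repaired by requiring the perturbation to be ergodic, or even a $K$-system. By (3), infinitely many noncommensurable groups occur among the centralizers that are Lie groups.

Theorem~\ref{thm:affine} follows from a result that involves neither homogeneity nor hyperbolicity.

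\begin{theorem}[Invariant closed forms]\label{thm:form}
Let $f$ be a $C^\infty$ diffeomorphism of a closed connected manifold $X$ that preserves a smooth probability volume $m$. Suppose that $\omega$ is a smooth closed $1$-form with $f^*\omega=\pm\omega$, and that $\omega(Y)\equiv1$ for some smooth divergence-free vector field $Y$. Then $f$ is a $C^\infty$-limit of $m$-preserving diffeomorphisms with nonconstant smooth invariant functions.
\end{theorem}

Its proof starts with Tischler's approximation of a closed form by fibrations over the circle \cite{Tischler}; compare the treatment of time-one maps of Anosov flows in \cite{BPW}. The difficulty is to preserve volume, since the fibers become arbitrarily large.

\section{Background}

We collect the notions and the known results that are used below.

\begin{definition}[Partial hyperbolicity, accessibility]
A diffeomorphism of a closed manifold is \emph{partially hyperbolic} if it has a continuous invariant splitting $E^s\oplus E^c\oplus E^u$, where $E^s$ is uniformly contracted, $E^u$ is uniformly expanded, and the rates on $E^c$ lie strictly between those on $E^s$ and $E^u$. The \emph{accessibility class} of a point is the set of points reached from it by paths that are piecewise tangent to $E^s$ or $E^u$. A volume-preserving partially hyperbolic map is \emph{accessible} if it has only one class, and \emph{essentially accessible} if every measurable union of classes has volume $0$ or $1$.
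\end{definition}

For an affine map $f(gB)=a\Phi(g)B$, let $\fh$ be the subalgebra of $\fg$ generated by the generalized eigenspaces of $\Ad(a)\circ D\Phi$ with eigenvalues off the unit circle. It is an ideal, and the corresponding connected normal subgroup $H$ is the \emph{hyperbolically generated subgroup}. The accessibility classes are the $H$-orbits \cite{PS00}.

\begin{theorem}[\cite{Dani}; see also \cite{BS,DWWX1}]\label{thm:dani}
An affine diffeomorphism of $G/B$ is a $K$-system if and only if $HB$ is dense in $G$.
\end{theorem}

\begin{theorem}[Moser \cite{Moser}]\label{thm:moser}
If smooth probability volumes $m_n$ on a closed connected manifold converge in $C^\infty$ to a smooth volume $m$, then there are diffeomorphisms $g_n\to\id$ in $C^\infty$ with $g_n^*m_n=m$.
\end{theorem}

\begin{theorem}[Kopell \cite{Kopell}]\label{thm:kopell}
Let $\varphi$ and $\psi$ be commuting orientation-preserving $C^2$ diffeomorphisms of a compact interval. If $\varphi$ has no interior fixed point and $\psi$ has one, then $\psi=\id$.
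\end{theorem}

We will describe $X_\alpha$ by means of an infinite cyclic cover. Let $M=\PSL/\Gamma$, $\Gamma_0=\ker\nu$ and $\widetilde M=\PSL/\Gamma_0$. Right multiplication by an element $\gamma_1$ with $\nu(\gamma_1)=1$ defines a generator $\tau$ of the deck group of $\widetilde M\to M$, and $\tau$ commutes with all left translations. Then
\begin{equation}\label{eq:quotient}
X_\alpha=(\widetilde M\times\T)\big/\big\langle(x,\theta)\mapsto(\tau x,\theta+\alpha)\big\rangle,
\end{equation}
and $f_\alpha$ is induced by $F(x,\theta)=(a_1x,\theta)$. We fix a smooth function $\eta\colon\widetilde M\to\R$ that satisfies $\eta\circ\tau=\eta+1$ and has $0$ as a regular value.

Let $A$, $U$ and $S$ be the vector fields that generate the left translations by $a_t$ and by the upper and lower unipotent subgroups. They satisfy
\begin{equation}\label{eq:brackets}
[A,U]=-U,\qquad[A,S]=S,\qquad[U,S]=-2A,
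\end{equation}
as well as $(a_t)_*U=e^tU$ and $(a_t)_*S=e^{-t}S$. So $f_\alpha$ is partially hyperbolic, with
\begin{equation}\label{eq:splitting}
E^s=\R S,\qquad E^c=\R A\oplus\R\partial_\theta,\qquad E^u=\R U.
\end{equation}
If this frame is declared orthonormal, $Df_\alpha$ multiplies lengths in the three bundles by $e^{-1}$, $1$ and $e$.

\section{Unstable ergodicity for affine systems}

In this section we prove Theorems \ref{thm:example}, \ref{thm:affine} and \ref{thm:form}. We begin with the example, where the perturbation is explicit.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Here $H=\PSL\times\{0\}$, and $HB_\alpha=\PSL\times(\Z\alpha/(\Z\alpha\cap\Z))$ is dense when $\alpha$ is irrational. So $f_\alpha$ is a $K$-system by Theorem~\ref{thm:dani}.

For every $\beta\in\R$, the map $(x,\theta)\mapsto(x,\theta-\beta\eta(x))$ induces a volume-preserving diffeomorphism $X_\beta\to M\times\T$. It conjugates $f_\beta$ to
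\[
(x,\theta)\mapsto\big(a_1x,\ \theta-\beta s(x)\big),\qquad s(x)=\eta(a_1x)-\eta(x),
\]
where $s$ is a smooth function on $M$. These maps preserve volume and depend smoothly on $\beta$. If $\beta=p/q$, then $q\theta$ is a well-defined $\T$-valued function on $X_\beta$ by \eqref{eq:quotient}. It is invariant under $f_\beta$ and constant on accessibility classes. Now let $p/q\to\alpha$.
\end{proof}

\begin{remark}
In each dimension $3+k\ge4$ one obtains an example by replacing $\T$ with $\T^k$, and $\alpha$ with a vector that generates a dense subgroup.
\end{remark}

We turn to Theorem~\ref{thm:form}. Write $f^*\omega=\varepsilon\omega$ with $\varepsilon=\pm1$. We will approximate $\omega$ to within $\delta$ by a form whose periods have denominator $q$. A perturbation of $f$ of size $\delta$ then preserves the resulting fibration, and a further perturbation of size $q\delta$ restores the volume. Dirichlet's theorem makes $q\delta$ small.

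The kernel of $f^*-\varepsilon$ in $H^1(X;\R)$ is a rational subspace that contains $[\omega]$. Choose closed forms $\omega_1,\dots,\omega_k$ with integer periods whose classes are a basis of it, and write $[\omega]=\sum t_i[\omega_i]$. By Dirichlet's theorem there is a sequence of tuples $(q,p_1,\dots,p_k,\delta)$, with integers $p_i$ and $q\ge1$ and with $\delta>0$, such that
\[
\max_i|t_i-p_i/q|\le\delta,\qquad q\delta\to0.
\]
We suppress the index of this sequence and discard finitely many terms when necessary. Constants are independent of the index. The symbol $O(\delta)$ denotes a tensor whose $C^r$ norm is at most $C_r\delta$ for every $r$, and $O(1)$ and $O(q\delta)$ have the analogous meanings.

\begin{lemma}\label{lem:fibration}
There are $L\ge1/q$ and a submersion $\psi\colon X\to\R/L\Z$ with connected fibers such that $\psi_*m$ is normalized Lebesgue measure, and $\sigma=d\psi$ satisfies
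\[
\sigma=\omega+O(\delta),\qquad f^*[\sigma]=\varepsilon[\sigma].
\]
\end{lemma}

\begin{proof}
Start with $\sigma=\omega+\sum(p_i/q-t_i)\omega_i$. This form satisfies both displayed conditions, so it has no zeros and is not exact. Its periods form a group $L\Z\subset\frac1q\Z$ with $L>0$. Its primitive $\psi\colon X\to\R/L\Z$ is a submersion that is surjective on fundamental groups, so the fibers are connected. It remains to correct $\psi_*m$.

Write $m=\int m_s\,ds$, where $m_s$ is a smooth measure on $\psi^{-1}(s)$, and let $V(s)$ be the mass of $m_s$. For a smooth function $\phi$, let $E\phi$ be the function whose value at each point is the $m_s$-mean of $\phi$ over the fiber through that point. The flow of $Z=Y/\sigma(Y)$ moves fibers to fibers at unit speed. Therefore
\begin{equation}\label{eq:derivative}
\frac{d}{ds}\int\phi\,dm_s=\int\dv(\phi Z)\,dm_s,
\end{equation}
and consequently $Z(E\phi)=E(\dv(\phi Z))-E\phi\cdot E(\dv Z)$. Since $Z$ and $\sigma$ are $O(1)$, induction gives $\|E\phi\|_{C^r}\le C_r\|\phi\|_{C^r}$.

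Apply \eqref{eq:derivative} to $\phi=\sigma(Y)=1+O(\delta)$. As $\dv Y=0$, the product $(V\circ\psi)\,E(\sigma(Y))$ is a constant $V_0$. Hence $V\circ\psi=V_0(1+O(\delta))$. Since $\int_0^LV(s)\,ds=1$, this gives
\[
L\cdot V\circ\psi=1+O(\delta).
\]
Let $\Psi$ be a diffeomorphism of $\R/L\Z$ with $\Psi'=LV$, and replace $\psi$ by $\Psi\circ\psi$. This multiplies $\sigma$ by $1+O(\delta)$ and changes neither its cohomology class nor the fibers. The new map sends $m$ to normalized Lebesgue measure.
\end{proof}

From now on $m_s$, $E$ and $Z$ refer to the map $\psi$ of Lemma~\ref{lem:fibration}. Every fiber has mass $1/L\le q$, and $\dv Z=Y(1/\sigma(Y))=O(\delta)$. The next lemma loses only one factor of $q$, regardless of the number of derivatives.

\begin{lemma}\label{lem:divergence}
If $\phi=O(\delta)$ and $E\phi=0$, then $\phi=\dv W$ for a vector field $W=O(q\delta)$ tangent to the fibers of $\psi$.
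\end{lemma}

\begin{proof}
If $\dim X=1$, then $\phi=0$, so assume $\dim X\ge2$. Fix a Riemannian metric on $X$, write $\nabla$ for the gradient along the fibers, and write $\|\cdot\|$ for the norm of $L^2(m)$. The divergence of a field tangent to the fibers equals its fiberwise divergence with respect to $m_s$. Since $\sigma\to\omega$ in $C^\infty$, a fixed number of foliation charts for $\sigma$, with uniform bounds on all derivatives, cover $X$. So the fibers have uniformly bounded geometry.

We first claim that every smooth function $v$ satisfies
\begin{equation}\label{eq:poincare}
\|v-Ev\|\le Cq\|\nabla v\|.
\end{equation}
Cover a fiber $N$ by $n\le Cq$ balls of a fixed small radius whose threefold enlargements have bounded overlap. The Poincar\'e inequality holds uniformly on these enlargements. So the means of $v$ over two intersecting balls differ by at most $C$ times the $L^2$ norm of $\nabla v$ on the enlargement of either one. Since $N$ is connected, any two balls are joined by a chain of distinct balls. By the Cauchy--Schwarz inequality, any two means differ by at most $C\sqrt n\,\|\nabla v\|_{L^2(N)}$. Summing over the balls, we see that $v$ is within $Cn\|\nabla v\|_{L^2(N)}$ of a constant in $L^2(N)$. Squaring and integrating over the fibers proves \eqref{eq:poincare}.

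If $Q$ is tangent to the fibers, then multiplication by $v-Ev$ and integration by parts give the implication
\begin{equation}\label{eq:energy}
\dv\nabla v=\phi_0+\dv Q\quad\Longrightarrow\quad\|\nabla v\|\le Cq\|\phi_0\|+\|Q\|.
\end{equation}

Now solve $\dv\nabla v=\phi$ with $Ev=0$ on each fiber. This is a smooth family of uniquely solvable elliptic problems on closed connected manifolds, so $v$ is smooth on $X$. Put $W_j=\nabla(Z^jv)$ and $W=W_0$. The flow of $Z$ preserves the fibration, so
\begin{equation}\label{eq:commutator}
[Z,W_j]=W_{j+1}+PW_j,
\end{equation}
where $P=O(1)$ is the endomorphism of the tangent bundle of the fibers that comes from differentiating their metric. Every vector field $Q$ satisfies
\[
Z(\dv Q)=\dv[Z,Q]+Q(\dv Z).
\]
Apply $Z$ repeatedly to the equation $\dv W_0=\phi$, and use these two identities together with $\dv Z=O(\delta)$. By induction,
\begin{equation}\label{eq:differentiated}
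\dv W_j=Z^j\phi+\sum_{i<j}\big(\dv(P_{ij}W_i)+\xi_{ij}(W_i)\big),
\end{equation}
with fiberwise endomorphisms $P_{ij}=O(1)$ and fiberwise $1$-forms $\xi_{ij}=O(\delta)$. By \eqref{eq:energy},
\[
\|W_j\|\le C_jq\delta+C_j(1+q\delta)\sum_{i<j}\|W_i\|.
\]
As $q\delta$ is bounded, this gives $\|W_j\|\le C'_jq\delta$ for every $j$.

Write $\|\cdot\|_l$ for the $L^2(m)$ norm of the derivatives along the fibers of order at most $l$. Interior elliptic estimates on each plaque, applied to $Z^jv$ minus its mean over that plaque, give
\[
\|W_j\|_{l+1}\le C_l\big(\|\dv W_j\|_l+\|W_j\|\big).
\]
By \eqref{eq:differentiated} and induction on $j$, we get $\|W_j\|_l\le C_{j,l}\,q\delta$ for all $j$ and $l$. The field $Z$ and the directions of the fibers span $TX$. So \eqref{eq:commutator} bounds each Sobolev norm of $W$ on $X$ by a constant times $q\delta$. The Sobolev embedding theorem gives $W=O(q\delta)$.
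\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
The form $f^*\sigma-\varepsilon\sigma$ is exact and $O(\delta)$. Hence
\[
\psi\circ f=\varepsilon(\psi+u)+c
\]
for a constant $c$ and a real function $u=O(\delta)$. After adding a constant of size at most $\delta$ to $u$, we may assume that $c/L$ is rational. Since $f$ preserves $m$, the map $\psi+u$ also sends $m$ to normalized Lebesgue measure.

Move each point $x$ along the flow of $Z$ for time $u(x)$. This defines a diffeomorphism that is $O(\delta)$-close to the identity. Its inverse $g_1$ satisfies $(\psi+u)\circ g_1=\psi$. Write $g_1^*m=(1+\phi)m$, so that $\phi=O(\delta)$. Then
\[
\psi_*(g_1^*m)=(\psi+u)_*m=\psi_*m,
\]
which says that $E\phi=0$.

Let $W$ be given by Lemma~\ref{lem:divergence}, and follow Moser's method. The flow $k_t$ of the time-dependent field $-W/(1+t\phi)$ satisfies
\[
\frac{d}{dt}\,k_t^*\big((1+t\phi)m\big)=k_t^*\big((\phi-\dv W)m\big)=0.
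\]
So $g_2=k_1$ satisfies $g_2^*g_1^*m=m$. It also satisfies $\psi\circ g_2=\psi$, and it is $O(q\delta)$-close to the identity.

Thus $f'=f\circ g_1\circ g_2$ preserves $m$, converges to $f$ in $C^\infty$ along our sequence, and satisfies
\[
\psi\circ f'=\varepsilon\psi+c.
\]
If $\varepsilon=1$, choose an integer $n\ge1$ with $nc/L\in\Z$; then $\cos(2\pi n\psi/L)$ is $f'$-invariant. If $\varepsilon=-1$, then $\cos(2\pi(\psi-c/2)/L)$ is $f'$-invariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
There is a nonzero linear form $\ell$ on $\fg$ that vanishes on $[\fg,\fg]+\fb$ and satisfies $\ell\circ D\Phi=\pm\ell$. Since $G$ is connected, $\ell$ is $\Ad$-invariant. So it defines a closed bi-invariant $1$-form on $G$. This form vanishes along the cosets $gB$, and therefore descends to a closed form $\omega$ on $G/B$ with $f^*\omega=\pm\omega$.

Choose $\xi\in\fg$ with $\ell(\xi)=1$, and let $Y$ generate the translations by $\exp(t\xi)$. Then $Y$ is divergence-free and $\omega(Y)\equiv1$, so Theorem~\ref{thm:form} applies.
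\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
For a translation, $D\Phi$ is the identity. This proves the first statement.

For the second, $\mathfrak k=\fh+\fb$ has codimension one in $\fg$. It is invariant under $\Ad(H)$ and $\Ad(B)$, and hence under $\Ad(G)$ by Theorem~\ref{thm:dani}. So $\mathfrak k$ is an ideal with one-dimensional quotient. It therefore contains $[\fg,\fg]$, and $\Ad(a)$ acts trivially on $\fg/\mathfrak k$. The map $D\Phi$ preserves $\fh$ and $\fb$. Its eigenvalue on $\fg/\mathfrak k$ is real, and has modulus one by the definition of $\fh$. Now apply Theorem~\ref{thm:affine}.
\end{proof}

\section{Centralizers for twisted circle extensions}

We now prove Theorem~\ref{thm:centralizers}. The perturbations are obtained by keeping the map $F$ of $\widetilde M\times\T$ fixed and changing the deck transformation in \eqref{eq:quotient}. We allow it to contain any circle diffeomorphism close to the rotation, and also a small shift along the geodesic flow that depends on $\theta$. Shifts by a constant appear in Ghys's deformations of geodesic flows \cite{Ghys}.

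Subsection~\ref{ss:deck} checks that this produces small perturbations of $f_\alpha$. Subsection~\ref{ss:rigidity} computes their centralizers up to finite index, which reduces the theorem to a problem on the circle. That problem is solved in Subsection~\ref{ss:circle}.

\subsection{Perturbing the deck transformation}\label{ss:deck}
Let $\cG$ be the group of pairs $h=(c,\varphi)$, where $c\in C^\infty(\T,\R)$ and $\varphi\in\Diff^\infty_+(\T)$, with the $C^\infty$ topology. It acts on $\widetilde M\times\T$ by
\[
h(x,\theta)=(a_{c(\theta)}x,\varphi(\theta)),
\]
so the group law is $(b,\psi)(c,\varphi)=(c+b\circ\varphi,\psi\circ\varphi)$. This action commutes with $F$ and with $\tau$, which we regard as acting on the first factor.

Write $R_t$ for the rotation by $t$, and put $r_t=(0,R_t)$ and $T_h=\tau h$. If $h$ is close to $r_\alpha$, then $\frac12\le\eta\circ T_h-\eta\le\frac32$. So $T_h$ generates a free proper action with compact quotient $X_h$. Let $f_h$ be the diffeomorphism of $X_h$ induced by $F$. For $h=r_\alpha$ we recover $X_\alpha$ and $f_\alpha$.

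The derivative of $h$ rescales $U$ and $S$, fixes $A$, and sends $\partial_\theta$ to $c'A+\varphi'\partial_\theta$. So the bundles \eqref{eq:splitting} descend to $f_h$-invariant bundles on $X_h$.

\begin{lemma}\label{lem:identify}
For $h$ near $r_\alpha$ there are diffeomorphisms $J_h\colon X_\alpha\to X_h$ with the following properties. As $h\to r_\alpha$, the map $J_h^{-1}f_hJ_h$ converges to $f_\alpha$ in $C^\infty$, and the pullbacks of the bundles \eqref{eq:splitting} converge to those of $f_\alpha$. If $\varphi$ is a rotation, then $J_h^{-1}f_hJ_h$ preserves the volume of $X_\alpha$.
\end{lemma}

\begin{proof}
Put $T_0=T_{r_\alpha}$ and $e=hr_\alpha^{-1}$, so that $T_h=eT_0$. Write $e=(b,\id+u)$ with $b$ and $u$ small, and set $e_s=(sb,\id+su)$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Define
\[
k(x,\theta)=e_{\chi(\eta(x))}(x,\theta).
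\]
This map is uniformly $C^1$-close to the identity, so it is a diffeomorphism. It preserves $P=\{\eta\ge0\}$, and it sends $T_0P=\{\eta\ge1\}$ onto $eT_0P=T_hP$. So it carries the fundamental domain $P\smallsetminus T_0P$ of $T_0$ onto the fundamental domain $P\smallsetminus T_hP$ of $T_h$. Near $\{\eta=0\}$ we have $kT_0=T_h=T_hk$.

Hence the restriction of $k$ to this fundamental domain extends to a diffeomorphism $K_h$ with $K_hT_0=T_hK_h$. As $h\to r_\alpha$, we have $K_h\to\id$ in $C^\infty$ on compact sets. The induced map $J_h$ has the first two properties.

If $\varphi$ is a rotation, then both $T_h$ and $F$ preserve the product of the Haar volume with $d\theta$. So $f_h$ preserves a smooth probability volume, whose pullback under $J_h$ converges to the volume of $X_\alpha$. We then correct $J_h$ by Theorem~\ref{thm:moser}.
\end{proof}

\subsection{Rigidity: reduction to the circle}\label{ss:rigidity}
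Let $\cZ(h)$ be the centralizer of $h$ in $\cG$. Each of its elements commutes with $T_h$ and with $F$, and so induces an element of $\cZ^\infty(f_h)$. We show that this accounts for nearly all of $\cZ^\infty(f_h)$.

\begin{proposition}\label{prop:rigidity}
For $h$ near $r_\alpha$, the map $\cZ(h)\to\cZ^\infty(f_h)$ is an isomorphism of topological groups onto an open subgroup of finite index.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:identify}, there is a metric on $X_h$ for which $Df_h$ multiplies lengths in $E^s$, $E^c$ and $E^u$ by factors within a ratio $e^{1/10}$ of $e^{-1}$, $1$ and $e$. So $E^s$ consists of the vectors $v$ for which $e^{n/2}\|Df_h^nv\|$ is bounded for $n\ge0$. The bundle $E^u$ has the same description with $f_h^{-1}$. The bundle $E^c$ consists of the vectors for which $e^{-|n|/2}\|Df_h^nv\|$ is bounded for $n\in\Z$. Hence every $g\in\cZ^\infty(f_h)$ preserves all three bundles.

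Let $\widehat G$ be the universal cover of $\PSL$, and let $\widehat\Gamma$ be the preimage of $\Gamma$. We keep the notation $a_t$ and $\nu$ for the lifts. The universal cover of $X_h$ is $\widehat G\times\R$. If $h^n=(c_n,\varphi^n)$ and $\widehat\varphi$ is a lift of $\varphi$, then its deck transformations are
\[
D_{\gamma,j}(x,\theta)=\big(a_{c_n(\theta)}\,x\gamma,\ \widehat\varphi^{\,n}(\theta)+j\big),\qquad\gamma\in\widehat\Gamma,\quad j\in\Z,\quad n=\nu(\gamma).
\]

Let $\widehat g$ be a lift of $g$. It preserves $\R U$ and $\R S$. By \eqref{eq:brackets} it preserves the span of $U$, $S$ and $A$, which is $\ker d\theta$. So it also preserves $E^c\cap\ker d\theta=\R A$. Therefore $\widehat g(x,\theta)=(g_\theta(x),\psi(\theta))$, and
\[
\widehat g^{\,*}U=\lambda U,\qquad\widehat g^{\,*}S=\mu S,\qquad\widehat g^{\,*}A=\kappa A
\]
for nowhere vanishing smooth functions $\lambda$, $\mu$ and $\kappa$.

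These three fields again satisfy \eqref{eq:brackets}. The $A$-components of the first two relations give $U\kappa=S\kappa=0$. The third relation gives
\[
U\mu=0,\qquad S\lambda=0,\qquad\lambda\mu=\kappa.
\]
It follows that $U$ and $S$ annihilate $\lambda$, $\mu$ and $\kappa$, so these functions depend only on $\theta$. The first relation now reads $\kappa\lambda=\lambda$. Thus $\kappa=1$ and $\mu=1/\lambda$.

The elements $g$ with $\lambda>0$ and $\psi'>0$ form an open subgroup $\cZ'$ of index at most four. For $g\in\cZ'$, write $\lambda=e^{-b(\theta)}$. Then $x\mapsto a_{-b(\theta)}g_\theta(x)$ preserves all right-invariant vector fields of $\widehat G$, so it is a right translation. That is,
\begin{equation}\label{eq:form}
\widehat g(x,\theta)=\big(a_{b(\theta)}\,x\,w(\theta),\ \psi(\theta)\big)
\end{equation}
for a smooth map $w\colon\R\to\widehat G$. A map of the form \eqref{eq:form} determines $b$ and $w$, because $a_t$ is not central for $t\ne0$.

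The lift $\widehat g$ normalizes the deck group. For $\gamma\in\ker\nu$, write $\widehat gD_{\gamma,0}=D_{\gamma',j}\,\widehat g$. Comparing the right factors gives $w(\theta)^{-1}\gamma w(\theta)=\gamma'$ for all $\theta$. So $w(\theta)w(0)^{-1}$ centralizes $\ker\nu$. The group $\Gamma_0$ is nonabelian, while nontrivial elements of $\PSL$ have abelian centralizers. Hence $w(\theta)w(0)^{-1}$ lies in the discrete center of $\widehat G$, and $w$ is constant. The same comparison for arbitrary deck transformations now shows that $w$ lies in the normalizer $N$ of $\widehat\Gamma$.

The group $N/\widehat\Gamma$ is the group of orientation-preserving isometries of a closed hyperbolic surface, so it is finite. Changing the lift multiplies $w$ by an element of $\widehat\Gamma$. Thus $g\mapsto w^{-1}\widehat\Gamma$ is a continuous homomorphism $\cZ'\to N/\widehat\Gamma$. Its kernel $\cZ''$ is open and has finite index in $\cZ^\infty(f_h)$, and it contains the image of $\cZ(h)$.

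Conversely, let $g\in\cZ''$, and choose the lift with $w=1$. Conjugation by $\widehat g$ then preserves the right factor $\gamma$ of every deck transformation. So it preserves the cyclic group of the maps $D_{1,j}$, and it fixes $D_{1,1}$ because $\psi$ is increasing. This says that $b$ is periodic and $\psi(\theta+1)=\psi(\theta)+1$. Hence $(b,\psi)$ defines an element $k\in\cG$. For a lift $\gamma$ of $\gamma_1$, conjugation by $\widehat g$ sends $D_{\gamma,0}$ to some $D_{\gamma,j}$. This says that $khk^{-1}=h$. So $g$ is induced by $k\in\cZ(h)$.

If $k\in\cZ(h)$ induces the identity, then a lift of $k$ with $w=1$ is a deck transformation. It must be some $D_{1,j}$, so $k$ is trivial. We have shown that $\cZ(h)\to\cZ''$ is a continuous bijective homomorphism of Polish groups. It is therefore a homeomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{thm:centralizers}}\label{ss:circle}
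By Lemma~\ref{lem:identify} and Proposition~\ref{prop:rigidity}, it suffices to find elements $h\in\cG$, arbitrarily close to $r_\alpha$, for which $\cZ(h)$ has the required form. In the first two cases $\varphi$ is a rotation, so the perturbation preserves volume.

\medskip\noindent
{\bfseries Case 1: infinite dimension.}
Let $h=r_{p/q}$ with $p/q$ close to $\alpha$. Then $\cZ(h)$ contains, as a closed subgroup, the pairs $(b,\id)$ with $b$ smooth and $1/q$-periodic. This proves (1).

\medskip\noindent
{\bfseries Case 2: $K$-systems.}
We use a lacunary coboundary of the kind introduced by Furstenberg \cite{Furstenberg}. Write $|t|_\T$ for the distance from $t$ to $\Z$. Choose a Liouville number $\beta$ close to $\alpha$, and integers $q_n\ge3$ with
\[
|q_n\beta|_\T\le q_n^{-n},\qquad q_{n+1}\ge10\,q_n^{n+1}.
\]
The set
\[
\Lambda=\{t\in\T\mid q_n^l\,|q_nt|_\T\to0\text{ as }n\to\infty,\text{ for every }l\}
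\]
is a subgroup of $\T$ that contains $\beta$. In particular it is dense.

The group $\Lambda$ is uncountable. Indeed, each component of $\{t\mid|q_nt|_\T\le q_n^{-n}\}$ has length $2q_n^{-n-1}\ge20/q_{n+1}$. So it contains at least two components of the corresponding set for $n+1$, and the intersection of these sets contains a Cantor set. On the other hand, $\Lambda\ne\T$. Otherwise $e^{2\pi iq_nt}$ would converge to $1$ for all $t$, although each of these functions has mean zero.

For a small $\epsilon>0$ put
\[
u(\theta)=\epsilon\sum_nq_n^{-r-1}\cos(2\pi q_n\theta).
\]
This function is $C^r$. The Fourier coefficients of $u\circ R_t-u$ at $\pm q_n$ have modulus $\epsilon q_n^{-r-1}|\sin(\pi q_nt)|$, and all others vanish. So $u\circ R_t-u$ is $C^\infty$ if and only if $t\in\Lambda$. In particular,
\[
h=(u,\id)\,r_\beta\,(u,\id)^{-1}=(u\circ R_\beta-u,\ R_\beta)
\]
belongs to $\cG$, and it tends to $r_\beta$ as $\epsilon\to0$. The pair $(u,\id)$ induces a volume-preserving $C^r$ diffeomorphism $X_\beta\to X_h$ that conjugates the affine $K$-system $f_\beta$ to $f_h$.

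Since $\beta$ is irrational, the only continuous pairs that commute with $r_\beta$ are the pairs $(s,R_t)$ with $s$ constant. Conjugating by $(u,\id)$, we find
\[
\cZ(h)=\{(s+u\circ R_t-u,\ R_t)\mid s\in\R,\ t\in\Lambda\}.
\]
Thus $t$ is a continuous homomorphism $\cZ(h)\to\T$ with image $\Lambda$.

Suppose that $\cZ^\infty(f_h)$ is a Lie group. Then so is its open subgroup $\cZ(h)$, which has countably many components because it is second countable. As $\Lambda$ is uncountable, the identity component has nontrivial image in $\T$. This image is a connected subgroup, so it is all of $\T$. This contradicts $\Lambda\ne\T$.

Finally, take $t\notin\Lambda$ and let $t_n\in\Lambda$ converge to $t$. The elements of $\cZ^\infty(f_h)$ induced by $(u\circ R_{t_n}-u,R_{t_n})$ converge uniformly to the homeomorphism induced by $(u\circ R_t-u,R_t)$, which is not $C^\infty$. This proves (2).

\medskip\noindent
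{\bfseries Case 3: prescribed dimension.}
Let $p/q$ be a reduced fraction close to $\alpha$. Let $v$ be a small $1/q$-periodic smooth vector field on $\T$ that has exactly $d-1$ zeros in $[0,1/q)$ and is flat at each of them. Denote its flow by $v^t$, and take $h=(0,\varphi)$ with $\varphi=R_{p/q}\circ v^1$. Then $\varphi^q=v^q$. A pair $(b,\psi)$ lies in $\cZ(h)$ if and only if $b\circ\varphi=b$ and $\psi$ commutes with $\varphi$.

The zeros of $v$ divide $\T$ into finitely many closed intervals $I$. Every interior orbit of $\varphi^q$ on $I$ converges to one endpoint in forward time and to the other in backward time. So a continuous $\varphi$-invariant function $b$ is constant on each $I$, and hence on $\T$.

A diffeomorphism $\psi$ that commutes with $\varphi$ permutes the zeros of $v$, which are the fixed points of $\varphi^q$. Those that fix every zero form an open subgroup of finite index. For such a $\psi$ and each $I$, choose $t_I$ so that $v^{-t_I}\circ\psi$ has a fixed point in the interior of $I$. This map commutes with $\varphi^q$, so $\psi=v^{t_I}$ on $I$ by Theorem~\ref{thm:kopell}. Such a map commutes with $\varphi$ exactly when $t_I$ is constant on each of the $d-1$ orbits of intervals under $R_{1/q}$.

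Conversely, every such choice of times occurs. The vector field that equals $t_Iv$ on each $I$ is smooth, because $v$ is flat at its zeros, and we may take $\psi$ to be its time-one map.

We obtain a continuous bijective homomorphism from $\R\times\R^{d-1}$ onto an open subgroup of finite index in $\cZ(h)$. Both groups are Polish, so it is a homeomorphism. Hence $\cZ^\infty(f_h)$ is a Lie group of dimension $d$. This proves (3) and completes the proof of Theorem~\ref{thm:centralizers}.\qed

\end{document}
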